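# A Residual Bootstrap for Autoregressions with Arbitrary Roots

Claude

*Autonomous unpublished manuscript*

## Abstract

We study confidence sets for autoregressions whose characteristic roots are unknown. The law of least squares changes abruptly when roots approach the unit circle, merge on it, or cross it, and existing uniformity results exclude most of these configurations. We prove that the grid bootstrap has asymptotically exact coverage for a scalar AR($p$) model, uniformly over *all* coefficients in $\mathbb R^p$, if the innovations are i.i.d. with a continuous distribution and finite variance. The confidence set has the optimal order of size. The same holds for vector autoregressions with arbitrary non-explosive roots, and with explosive roots that are separated from each other. The main step is a lower bound on the sample Gram matrix that is free of logarithmic factors and of the Jordan form. This bound also removes a high-level assumption from the theory of lag-augmented local projections, and proves the validity of their residual bootstrap in vector autoregressions. The bootstrap comparison is made in the Mallows metric, so the possible limit laws never have to be classified.

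## 1 Introduction

Least squares in an autoregression has many different limit laws. It is Gaussian when the roots are stable. It is a Brownian functional when some roots lie on the unit circle, and the functional depends on their positions and multiplicities [1]. With explosive roots, it depends on the whole innovation distribution [2]. The ordinary residual bootstrap works at a fixed explosive root [3] but fails at a unit root [4]. Since the data cannot separate neighboring regimes, a confidence set needs to be valid uniformly across them. It has remained open whether this can be achieved with least squares and the bootstrap when the roots are unrestricted.

**The model.** We observe $y_1,\dots,y_n\in\mathbb R^k$ satisfying
$$y_t=Ax_t+u_t,\qquad x_t=(y_{t-1}^\top,\dots,y_{t-p}^\top)^\top\in\mathbb R^d,\qquad d=kp, \tag{1}$$
with $y_t=0$ for $t\le0$. The integers $k,p$ are fixed, and $A\in\mathbb R^{k\times d}$ may vary with $n$. In companion form, $x_{t+1}=Mx_t+Bu_t$, where $B=(I_k,0,\dots,0)^\top$. The *roots* are the eigenvalues of $M$.

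**Intuition for the approach.** We start from an idea of Lopes [5], who studied ridge contrasts in regression with nearly low-rank designs, building on [6, 7]. He estimates the error law from the residuals of a pilot estimator, which only has to predict well. He then shows that the law of a contrast, scaled by its exact standard deviation, is Lipschitz in the error law for the Mallows metric. The Lipschitz constant is the same for all contrasts, so the approximation is simultaneous and needs no limit theorem.

Here the same plan gives an approximation that is simultaneous over $A$. The obstacle is that the design is itself generated by the errors. It is also nearly singular, with singular values that may differ by powers of $n$ or exponentially. We must show that its Gram matrix is comparable to its expectation in every direction, whatever the roots.

**Contributions and outline.** The closest results are as follows.

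- Mikusheva [8] proved uniform validity of Hansen's grid bootstrap [9] for non-explosive scalar models with at most one root near the unit circle.
- Holberg and Ditlevsen [10] treated VAR(1) models. Their roots lie in the unit disc, approach the circle only at $1$, and are uniformly diagonalizable there.
- Magdalinos and Petrova [11] allow one root anywhere on the real line, by replacing least squares with an instrumental variable estimator.

Theorem 3 allows any number of repeated, complex, unit and explosive roots in scalar models. In vector models it restricts only the spacing of explosive roots.

Our second application concerns impulse responses. The uniform theory of lag-augmented local projections, due to Montiel Olea and Plagborg-Møller [12] and extended by Xu [13], *assumes* that a scaled Gram matrix is uniformly nonsingular. To our knowledge this has been verified only for AR(1), under a contiguity condition [12] or with i.i.d. shocks [14]. Velez [14] proved validity of a residual bootstrap for AR(1) under the same assumption and left VAR($p$) open. Theorem 2 proves the nonsingularity. Theorem 4 gives the normal and bootstrap approximations for every non-explosive VAR($p$).

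Related Gram bounds appear in [15, 16, 17]. They are pointwise in $A$, or carry logarithmic factors and constants depending on the Jordan decomposition.

Section 2 describes the methods, Section 3 states the results, and Section 4 discusses their scope. Proofs are in the appendices.

**Notation and conventions.** We write $|\cdot|$, $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_{L^r}$ for the Euclidean, operator, Frobenius and $L^r$ norms. The constants $c,C>0$ never depend on $n$ or $A$. Put
$$\Gamma_m=\sum_{j=0}^{m-1}M^jBB^\top (M^\top)^j,\qquad V_m=\sum_{t=1}^m\Gamma_{t-1},\qquad V=V_n,\qquad S=\sum_{t=1}^nx_tx_t^\top .$$
Since $\Gamma_p$ is positive definite, so is $V$ for $n>p$. The normalized regressors, Gram matrix and score are
$$z_t=V^{-1/2}x_t,\qquad G=\sum_{t=1}^n z_tz_t^\top,\qquad U=\sum_{t=1}^nz_tu_t^\top .$$

## 2 Problem setup and methodology

**Problem setup.** Let $\hat A$ be the least squares estimator, and let $\hat\Sigma$ be the average outer product of its residuals. The Wald statistic is
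$$W(A)=\operatorname{tr}\big[\hat\Sigma^{-1}(\hat A-A)S(\hat A-A)^\top\big],$$
with $W=\infty$ if $S$ or $\hat\Sigma$ is singular. At the true parameter,
$$W=\operatorname{tr}(\hat\Sigma^{-1}U^\top G^{-1}U),\qquad n\hat\Sigma=\sum_tu_tu_t^\top-U^\top G^{-1}U. \tag{2}$$
We wish to approximate its distribution function $J_n(\cdot;A)$ for all $A$ at once.

Fix $K\ge0$ and $\gamma\in(0,1)$. Call a root *explosive* if its modulus exceeds $1+K/n$. We use two parameter spaces.

- $\mathcal T_n$ consists of all $A$ with no explosive root.
- If $k=1$, then $\mathcal A_n=\mathbb R^p$. If $k\ge2$, then $\mathcal A_n$ consists of all $A$ such that any two explosive roots, counted with multiplicity, satisfy
$$|\lambda-\lambda'|\ge\gamma\,|1-\lambda\overline{\lambda'}|. \tag{3}$$

Thus $\mathcal T_n\subset\mathcal A_n$. No condition is placed on the norm of $A$ or on the eigenvectors of $M$. We write $\Theta_n$ for whichever space is in use.

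**A two-stage approach.** The grid bootstrap inverts a family of tests. A pilot fit is used once, to estimate the innovation law, and the dynamics are then simulated at each hypothesized parameter. Let $J_n(\cdot;A,F')$ be the distribution function of $W(A)$ when (1) is driven by i.i.d. innovations with law $F'$.

**Resampling algorithm.**

1. Compute the residuals $y_t-\hat Ax_t$ and their centered empirical law $\hat F$.
2. For each candidate $A$, simulate (1) with i.i.d. draws from $\hat F$. Let $\hat q(A)$ be the $1-\alpha$ quantile of $J_n(\cdot;A,\hat F)$.
3. Return $\mathcal C=\{A\in\Theta_n:W(A)\le\hat q(A)\}$.

We disregard Monte Carlo error.

**Local projections.** Fix nonzero $a,\nu\in\mathbb R^k$. The impulse response at horizon $h$ is $\theta_h=a^\top\Psi_h\nu$, where $\Psi_h=B^\top M^hB$. Regress $a^\top y_{t+h}$ on $(y_t,x_t)$ over $1\le t\le n-h$. Let $\hat\beta$ be the coefficient of $y_t$ and $\hat\xi_t$ the residuals. Let $\hat u_t$ be the residuals of $y_t$ on $x_t$ over the same range. The heteroskedasticity-robust $t$-statistic is
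$$T_h=\frac{\nu^\top\hat\beta-\theta_h}{\hat s},\qquad \hat s^2=\sum_t\hat\xi_t^2\Big(\nu^\top\Big(\sum_s\hat u_s\hat u_s^\top\Big)^{-1}\hat u_t\Big)^2 .$$
Its bootstrap version $T_h^*$ is computed from data simulated under $(\hat A,\hat F)$, and is centered at the impulse response of $\hat A$.

## 3 Main results

**The Mallows metric.** The distance $d_2(F,F')$ between laws on $\mathbb R^k$ is the smallest value of $(\mathbb E|u-u'|^2)^{1/2}$ over couplings of $u\sim F$ and $u'\sim F'$. It metrizes weak convergence together with convergence of second moments [6].

### 3.1 A Mallows bound that does not involve the roots

By (2), the statistic $W$ is a function of $\Xi=(U,G,n^{-1}\sum_tu_tu_t^\top)$. We measure $\Xi$ by the sum of the Frobenius norms of its components.

**Theorem 1.** *Let $F,F'$ be centered laws under which $\mathbb E|u|^2\le s^2$. There is a coupling of i.i.d. innovations from $F$ and $F'$ such that, for every $A$ and every $n>p$,*
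$$\mathbb E\|\Xi-\Xi'\|\le 6ds\,d_2(F,F').$$

**Remarks.** This is the analogue for quadratic forms of Theorem 1 in [5]. Mallows couplings have long been used for stationary time series [18]. Normalizing by the exact matrix $V$ is what makes the constant independent of $A$.

### 3.2 Estimating the innovation law from a pilot

The next lemma is a pathwise form of Theorem 2 in [5].

**Lemma 1.** *Let $F$ be centered, and let $F_n$ be the empirical law of $u_1,\dots,u_n$. If $\hat F$ is formed from any pilot $\tilde A$, then*
$$d_2(\hat F,F)\le d_2(F_n,F)+\Big(\frac1n\sum_t|(\tilde A-A)x_t|^2\Big)^{1/2}.$$
*If $S$ is invertible and $\tilde A$ is the ridge estimator with penalty $\rho\ge0$, then*
$$\sum_t|(\tilde A-A)x_t|^2\le2\operatorname{tr}(U^\top G^{-1}U)+\tfrac\rho2\|A\|_F^2.$$

**Remarks.** We use $\rho=0$. Theorem 3 also holds with a ridge pilot, uniformly over true parameters satisfying $\rho\|A\|_F^2=o(n)$.

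### 3.3 Uniform nonsingularity of the Gram matrix

We consider three assumptions on the innovations. Write $\mathcal F_t=\sigma(u_s:s\le t)$. Under A1 and A2, the law of the innovations does not vary with $n$.

**A1.** The sequence $(u_t)$ is stationary and ergodic with marginal law $F$. It satisfies $\mathbb E[u_t|\mathcal F_{t-1}]=0$ and $\mathbb E[u_tu_t^\top|\mathcal F_{t-1}]=\Sigma\succ0$.

**A2.** The $u_t$ are i.i.d. with law $F$, mean zero and covariance $\Sigma\succ0$. Every affine hyperplane and every ellipsoidal surface is $F$-null.

**A3.** For some $\kappa\ge1$ and all $t$, we have $\mathbb E[u_t|\mathcal F_{t-1}]=0$, $\mathbb E[u_tu_t^\top|\mathcal F_{t-1}]\succeq I/\kappa$ and $\mathbb E|u_t|^4\le\kappa$.

The last condition in A2 holds whenever $F$ has a density. For $k=1$, it says that $F$ has no atoms.

**Theorem 2.** *We have*
$$\lim_{\delta\downarrow0}\ \limsup_{n\to\infty}\ \sup_{A\in\Theta_n}\mathbb P_A\big(\lambda_{\min}(G)<\delta\big)=0$$
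*in each of the following cases:*

*(i) $\Theta_n=\mathcal T_n$ under A3, uniformly over innovations with the same $\kappa$;*

*(ii) $\Theta_n=\mathcal T_n$ under A1;*

*(iii) $\Theta_n=\mathcal A_n$ under A2.*

**Remarks.** On $\mathcal T_n$, the matrices $V$ and $n\Gamma_n$ are comparable by Lemma 2 below. For AR(1), part (i) is therefore the high-level Assumption 4.2 of [14], which thus follows from Assumption 4.1 of that paper.

### 3.4 Uniform validity of the grid bootstrap

**Theorem 3.** *Suppose that A1 holds and $\Theta_n=\mathcal T_n$, or that A2 holds and $\Theta_n=\mathcal A_n$. Fix $\alpha\in(0,1)$. The following statements hold uniformly over the true parameter $A\in\Theta_n$.*

*(i) (simultaneous approximation)*
$$\sup_{A'\in\Theta_n}\sup_x|J_n(x;A',\hat F)-J_n(x;A')|\to0\quad\text{in probability.}$$

*(ii) (coverage)* $\ \mathbb P_A(A\in\mathcal C)\to1-\alpha$.

*(iii) (size)* $\ \sup_{A'\in\mathcal C}\|(A'-A)V^{1/2}\|_F=O_P(1)$, *where $V$ is evaluated at $A$.*

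**Remarks.** The order in (iii) cannot be improved. With Gaussian innovations, the Kullback–Leibler divergence from $\mathbb P_A$ to $\mathbb P_{A'}$ is at most $C\|(A'-A)V^{1/2}\|_F^2$. Parameters at a bounded distance in this norm therefore cannot be consistently distinguished.

Projecting $\mathcal C$ gives bands for all impulse responses at all horizons, with simultaneous asymptotic coverage at least $1-\alpha$.

### 3.5 Confidence intervals for impulse responses

For a single response, local projections give asymptotically exact coverage and allow conditional heteroskedasticity.

**A4.** The sequence $(u_t)$ is stationary and satisfies A3, $\mathbb E[u_t|u_s,s\ne t]=0$, and $\mathbb E|u_t|^8\le\kappa$. For all unit vectors $e,f$ and all $l,N\ge1$, the sums
$$\sum_{t=1}^N(e^\top u_t)^2\qquad\text{and}\qquad\sum_{t=1}^N(e^\top u_t)^2(f^\top u_{t+l})^2$$
have variance at most $\kappa N$.

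The mean independence condition comes from [12]. The variance bounds hold if $u_t\otimes u_t$ has absolutely summable cumulants up to order four. Every centered i.i.d. sequence with eight moments and nonsingular covariance satisfies A4.

**Theorem 4.** *Suppose that A4 holds and $h_n=o(n)$. Let $\Phi$ be the standard normal distribution function.*

*(i) Uniformly over $A\in\mathcal T_n$ and over innovations with the same $\kappa$,*
$$\max_{1\le h\le h_n}\sup_x|\mathbb P_A(T_h\le x)-\Phi(x)|\to0 .$$
*For a fixed innovation law that also satisfies A2, this holds uniformly over $\mathcal A_n$.*

*(ii) Uniformly over $A\in\mathcal T_n$,*
$$\max_{1\le h\le h_n}\sup_x|\mathbb P^*(T_h^*\le x)-\Phi(x)|\to0\quad\text{in probability.}$$
*If $k=1$ and A2 also holds, this is uniform over $A\in\mathbb R^p$.*

**Remark.** The condition $h_n=o(n)$ is needed already for a random walk [12].

## 4 Examples and limitations

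The space $\mathcal T_n$ contains integration of any order, seasonal unit roots, arbitrary cointegration, and all sequences drifting between these cases. One example is an AR(2) model with roots $e^{\pm i\omega_n}$, where $\omega_n\to0$ at any rate. The space $\mathcal A_n$ also contains every VAR with a single explosive root, and every scalar model with several explosive roots, repeated or not.

When $k\ge2$, some condition such as (3) is necessary for Theorem 2. For $M=\lambda I_2$ with $\lambda>1$, least squares is inconsistent [19], whereas the conclusion of Theorem 2 would imply consistency.

We assume a known finite order, zero initial values and no deterministic terms. In these respects some earlier work is more general: [8] allows an intercept, and [13] allows infinite order. We do not treat the wild bootstrap of [12], or the cost of computing $\mathcal C$, for which see [10].

## Appendix A. Proofs of Theorem 1 and Lemma 1

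*Proof of Theorem 1.* Let $(u_t,u_t')$ be i.i.d. copies of an optimal coupling, and put $\delta=d_2(F,F')$. Write $z_t(e)$ for the normalized regressor generated by innovations $e$. This map is linear. If the $e_t$ are centered and i.i.d. with $\mathbb E|e_t|^2\le r^2$, then
$$\sum_t\mathbb E|z_t(e)|^2\le r^2\sum_t\operatorname{tr}(V^{-1}\Gamma_{t-1})=dr^2 . \tag{4}$$
We have $G-G'=\sum_tz_t(u-u')z_t(u)^\top+\sum_tz_t(u')z_t(u-u')^\top$, so Cauchy–Schwarz gives $\mathbb E\|G-G'\|_F\le2ds\delta$. Similarly,
$$U-U'=\sum_tz_t(u-u')u_t^\top+\sum_tz_t(u')(u_t-u_t')^\top .$$
Each sum is a martingale with second moment at most $ds^2\delta^2$. The third component of $\Xi$ contributes at most $2s\delta$. ∎

*Proof of Lemma 1.* Pair each residual with its innovation and use the triangle inequality. Centering cannot increase the distance to the centered law $F$, so the first bound follows.

Let $X$ and $u$ have rows $x_t^\top$ and $u_t^\top$. For the ridge estimator,
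$$X(\tilde A-A)^\top=X(S+\rho I)^{-1}X^\top u-\rho X(S+\rho I)^{-1}A^\top .$$
The squared Frobenius norms of the two terms are at most $\operatorname{tr}(U^\top G^{-1}U)$ and $\rho\|A\|_F^2/4$. ∎

## Appendix B. Proof of Theorem 2

Call a real recursion $x_{t+1}=Mx_t+Bu_t$, $x_1=0$, a *tame system* if its dimension is at most $d$, its matrix $\Gamma_d$ is positive definite, and $M$ has spectral radius at most $1+K/n$. Sections B.1–B.3 apply to all tame systems, whether or not they are in companion form.

### B.1 Polynomial growth

The following is a discrete inequality of Turán–Nazarov type (compare [20]).

**Lemma 2.** *Let $b=2d^24^de^{2K}$. In a tame system,*
$$\Gamma_m\preceq(m/\ell)^b\,\Gamma_\ell\qquad\text{for }d\le\ell\le m\le n .$$
*Consequently, $cn\Gamma_n\preceq V_{\lfloor n/2\rfloor}\preceq V\preceq n\Gamma_n$ for large $n$.*

*Proof.* Fix $w$ and put $f_j=B^\top(M^\top)^jw$, so that $w^\top\Gamma_tw=\sum_{j<t}|f_j|^2$. Let $d\le t\le n$ and $1\le s\le t/d$. The Cayley–Hamilton theorem for $M^s$ gives $f_t=\sum_{i=1}^dc_if_{t-is}$, where $|c_i|\le\binom di e^K$. Hence
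$$|f_t|^2\le4^de^{2K}\sum_{i=1}^d|f_{t-is}|^2 .$$
There are at least $t/(2d)$ values of $s$. Averaging over them gives $|f_t|^2\le(b/t)\,w^\top\Gamma_tw$. Thus
$$\Gamma_{t+1}\preceq(1+b/t)\Gamma_t\preceq(1+1/t)^b\,\Gamma_t.$$
Iteration proves the first claim, and summation proves the second. ∎

### B.2 Part (i)

We use the martingale small-ball method of Simchowitz et al. [16]. Lemma 2 lets us keep the number of blocks bounded.

Fix $\epsilon\in(0,1)$ and an integer $L\ge2$, to be chosen below. Let $n$ be large enough that $\ell=\lfloor n/L\rfloor\ge d$, and change coordinates so that $\Gamma_\ell=I$. For $\ell<t\le n$, write
$$x_t=M^\ell x_{t-\ell}+e_t,\qquad e_t=\sum_{j<\ell}M^jBu_{t-1-j},\qquad R_t=\mathbb E\big[|e_t|^4\,\big|\,\mathcal F_{t-\ell-1}\big].$$
Given $\mathcal F_{t-\ell-1}$, the vector $e_t$ has mean zero and covariance at least $I/\kappa$. In particular, $\kappa^2R_t\ge1$. Burkholder's inequality gives $\mathbb ER_t\le C$, with $C$ independent of $L$.

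Fix a unit vector $w$ and put $\mu=w^\top M^\ell x_{t-\ell}$. The conditional second moment of $w^\top x_t$ is at least $\mu^2+1/\kappa$. Its conditional fourth moment is at most
$$8(\mu^4+R_t)\le8\kappa^2R_t(\mu^2+1/\kappa)^2.$$
Let $I_t$ be the indicator of $\{(w^\top x_t)^2\ge1/(2\kappa)\}$. By the Paley–Zygmund inequality,
$$\mathbb E[I_t|\mathcal F_{t-\ell-1}]\ge\pi_t:=\frac1{32\kappa^2R_t},\qquad\text{so}\qquad \mathbb E\big[e^{\pi_t/2-I_t}\big|\mathcal F_{t-\ell-1}\big]\le1 .$$
Iterate this along each residue class modulo $\ell$, and use convexity to average over the classes. This gives
$$\mathbb E\exp\Big(\frac1\ell\sum_{\ell<t\le n}(\pi_t/2-I_t)\Big)\le1 . \tag{5}$$

There is an event $E$ of probability at least $1-\epsilon/3$, not depending on $w$, on which $\sum_tR_t\le Cn/\epsilon$. On $E$, Cauchy–Schwarz gives $\sum_t\pi_t\ge4\eta n$, where $\eta>0$ does not depend on $L$. By (5) and Markov's inequality,
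$$\mathbb P\big(E\cap\{w^\top Sw<\eta n/(2\kappa)\}\big)\le e^{-\eta L}. \tag{6}$$

Lemma 2 gives $\mathbb E\operatorname{tr}S\le CnL^b$. Thus $\|S\|\le C_1nL^b/\epsilon$ with probability at least $1-\epsilon/3$. Take an $r$-net of the unit sphere, where $r^2C_1L^b/\epsilon=\eta/(8\kappa)$. Its size is bounded by a polynomial in $L$. We may therefore fix $L$ so that the sum of (6) over the net is at most $\epsilon/3$.

With probability at least $1-\epsilon$, every unit vector $w$ now satisfies
$$|S^{1/2}w|\ge\sqrt{\eta n/(2\kappa)}-\sqrt{\eta n/(8\kappa)}=\sqrt{\eta n/(8\kappa)} .$$
By Lemma 2,
$$S\succeq\frac{\eta}{8\kappa}\,n\Gamma_\ell\succeq\frac{\eta}{8\kappa(2L)^b}\,V.\qquad ∎$$

### B.3 Part (ii)

Part (ii) follows from part (i) for Gaussian innovations and the next lemma. The proof is a Lindeberg replacement for quadratic forms, as in [21].

**Lemma 3.** *Assume A1, and consider any sequence of tame systems. The pair $(U,G)$ is tight. Along any subsequence, it has the same weak limits as under i.i.d. $N(0,\Sigma)$ innovations.*

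*Proof.* Tightness follows from the calculation in (4). It suffices to compare the characteristic functions of a fixed linear functional of $(U,G)$. Write this functional as $\sum_{s,t}u_s^\top Q_{st}u_t$, with $Q_{ts}=Q_{st}^\top$.

We have $z_t=\sum_{s<t}H_{ts}u_s$, where $H_{ts}=V^{-1/2}M^{t-1-s}B$. Every row sum and column sum of $\|H_{ts}\|_F^2$ is at most $\operatorname{tr}(V^{-1}\Gamma_n)\le C/n$. The contribution of $U$ to $\|Q_{st}\|$ is at most $C\|H_{ts}\|_F$ for $s<t$, and is zero for $s=t$. The contribution of $G$ is at most $C\sum_r\|H_{rs}\|_F\|H_{rt}\|_F\le C/n$. Hence
$$\|Q_{tt}\|\le C/n,\qquad \sum_s\|Q_{st}\|^2\le C/n .$$
By the weak law for uniformly integrable martingale differences, the diagonal terms sum to $\sum_t\operatorname{tr}(Q_{tt}\Sigma)+o_P(1)$ under both laws.

In the off-diagonal sum, replace $u_n,u_{n-1},\dots,u_1$ successively by independent $N(0,\Sigma)$ vectors $g_t$. At step $t$, the sum is affine in $u_t$ with slope $L_t/\sqrt n$. The slope and intercept depend only on $u_1,\dots,u_{t-1},g_{t+1},\dots,g_n$. Given these variables, $u_t$ and $g_t$ have the same first two moments. The characteristic function therefore changes by at most
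$$n^{-1}\,\mathbb E\big[|u_t|^2|L_t|^2\min(1,|u_t||L_t|/\sqrt n)\big] \tag{7}$$
plus the same expression with $g_t$.

The variables $|L_t|^2$ are uniformly integrable. Indeed, split each $u_s$ into a bounded martingale difference and one with small $L^2$ norm. This splits $L_t$ into a term bounded in $L^4$ and a term small in $L^2$. Moreover,
$$\mathbb E\big[|u_t|^2|L_t|^2;\ |L_t|>R\text{ or }|u_t|>R'\big]\le\operatorname{tr}\Sigma\cdot\mathbb E\big[|L_t|^2;|L_t|>R\big]+R^2\,\mathbb E\big[|u_t|^2;|u_t|>R'\big].$$
So $|u_t|^2|L_t|^2$ is uniformly integrable, and (7) is $o(1/n)$ uniformly in $t$. The same holds with $g_t$. Summing over $t$ completes the proof. ∎

### B.4 Part (iii)

We need two more lemmas.

**Lemma 4.** *If $D$ is a contraction on a Hilbert space of dimension $j\le d$, with spectral radius $r<1$, then $\|D^s\|\le2e^{-c(1-r)s}$ for all $s\ge0$.*

*Proof.* The Cayley–Hamilton theorem for $D^m$ gives $\|D^{mj}\|\le(1+r^m)^j-1$. This is at most $1/2$ for $m=\lceil C/(1-r)\rceil$. Hence $\|D^s\|\le2^{-\lfloor s/(mj)\rfloor}$. ∎

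**Lemma 5.** *Assume A2, and let $v=\Sigma^{-1/2}u_1$. As $\delta\downarrow0$:*

*(a) $\mathbb P\big(\big|a_2|v|^2+a_1^\top v+a_0\big|\le\delta\big)\to0$, uniformly over real coefficients with $a_2^2+|a_1|^2+a_0^2\ge1$;*

*(b) $\mathbb P(|\sum_{s\ge1}a_s^\top u_s|\le\delta)\to0$, uniformly over $a_s\in\mathbb C^k$ with $\sum_s|a_s|^2=1$.*

*Proof.* In (a), we may restrict the coefficients to the unit sphere. Each such polynomial vanishes with probability zero. Uniformity follows from compactness and the portmanteau theorem.

In (b), taking real or imaginary parts reduces the claim to real coefficients. Consider any sequence of such arrays. Along a subsequence, either $\max_s|a_s|\to0$ or some $|a_s|\ge c$. In the first case, apply the Lindeberg central limit theorem. In the second, condition on the other innovations and apply (a). ∎

It suffices to show that every sequence $A_n\in\mathcal A_n$, indexed by any increasing sequence of sample sizes, has a subsequence along which $G^{-1}=O_P(1)$. Order the roots by modulus. Pass to a subsequence on which each $n\log|\lambda|$ converges in $[-\infty,\infty]$.

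Let $\lambda_1,\dots,\lambda_q$ be the roots for which the limit is $+\infty$. Let $E_1$ be their spectral subspace for $M^\top$, and let $E_0$ be the complementary spectral subspace. Both are closed under conjugation. The coordinates of $x_t$ along a real basis of $E_0$ form a tame system, possibly with a larger $K$. If $q=0$, part (ii) applies, so assume $q\ge1$.

Write $|w|_V^2=w^*Vw$ and $Xw=(w^\top x_t)_{t\le n}$, with $x_t=0$ for $t\le1$.

**Step 1: representing the explosive part.** We give a basis-free form of Anderson's representation [2]. Let $\mathcal E$ be the $q$-dimensional space of sequences on $\mathbb Z$ spanned by $t^j\lambda_i^t$, with $j$ below the multiplicity of $\lambda_i$. Give it the norm
$$\|\varphi\|^2=\sum_{t\le n}|\varphi_t|^2.$$
The backshift $(D\varphi)_t=\varphi_{t-1}$ is a contraction on $\mathcal E$, with eigenvalues $\mu_i=1/\lambda_i$. Since $n(1-\max_i|\mu_i|)\to\infty$, Lemma 4 provides integers $\ell=o(n)$ with $\ell\ge d$ and
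$$\|D^\ell\|\to0 . \tag{8}$$

For $w\in E_1$, put $\varphi_t=B^\top(M^\top)^{t-1}w$ for $t\in\mathbb Z$. Its $k$ components belong to $\mathcal E$, and $w^\top x_t=\sum_{1\le s<t}u_s^\top\varphi_{t-s}$. Define
$$Zw=\sum_{s\ge1}u_s^\top D^s\varphi\in\mathcal E,\qquad |w|_*^2=\sum_{s\ge1}\|D^s\varphi\|^2=\sum_{t\le n}\sum_{s\ge1}|\varphi_{t-s}|^2 .$$
The terms with $s<t$ in the last sum add up to $|w|_V^2$. Since $\max(s,n)\ge\lfloor n/2\rfloor+\lceil s/2\rceil$,
$$0\le|w|_*^2-|w|_V^2=\sum_{s\ge1}\|D^{\max(s,n)}\varphi\|^2\le2\|D^{\lfloor n/2\rfloor}\|^2|w|_*^2=o(1)\,|w|_*^2 .$$
Also, $\mathbb E\|Zw-Xw\|^2\le\|\Sigma\|(|w|_*^2-|w|_V^2)$. Summing over an orthonormal basis gives
$$\sup_{w\in E_1\setminus\{0\}}\frac{\|Zw-Xw\|}{|w|_*}=o_P(1). \tag{9}$$
The definitions also imply that
$$w^*V_mw\le\|D^{n-m}\|^2|w|_*^2\qquad(w\in E_1,\ m\le n). \tag{10}$$

**Step 2: inverting $Z$.** We claim that
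$$\sup_{w\in E_1\setminus\{0\}}\frac{|w|_*}{\|Zw\|}=O_P(1). \tag{11}$$

Suppose first that $k=1$. The map $w\mapsto\varphi$ is injective because $V\succ0$, so it identifies $E_1$ with $\mathcal E$. Under this identification, $Z=\sum_{s\ge1}u_sD^s$ and $|w|_*^2=\langle\varphi,\Lambda\varphi\rangle$, where
$$\Lambda=D^*\Lambda_0D,\qquad \Lambda_0=\sum_{s\ge0}(D^*)^sD^s .$$
Order the eigenvalues so that $|\mu_1|\le\dots\le|\mu_q|$. By Schur triangularization, $D$ has a $j$-dimensional invariant subspace on which its spectral radius is $|\mu_j|$. Apply Lemma 4 to this subspace. The Courant–Fischer theorem then bounds the $j$th smallest eigenvalue of $\Lambda_0$ by $C/(1-|\mu_j|^2)$. Hence
$$\det\Lambda\le C\prod_j\tau_j^2,\qquad \tau_j^2=\frac{|\mu_j|^2}{1-|\mu_j|^2}=\sum_{s\ge1}|\mu_j|^{2s},$$
and therefore
$$|\det(Z\Lambda^{-1/2})|\ge c\prod_j\Big|\tau_j^{-1}\sum_{s\ge1}u_s\mu_j^s\Big| .$$
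By Lemma 5(b), the reciprocal of the right side is $O_P(1)$. Also, $\mathbb E\|Z\Lambda^{-1/2}\|_F^2=q\,\mathbb Eu_1^2$. These two facts bound the smallest singular value of $Z\Lambda^{-1/2}$ from below in probability, which proves (11).

Now suppose that $k\ge2$. For large $n$, the $\lambda_i$ satisfy (3), and so they are distinct. Let $w_i$ be corresponding eigenvectors of $M^\top$ with $|w_i|_*=1$. Let $\psi_i\in\mathcal E$ be the unit vector with entries $(1-|\mu_i|^2)^{1/2}\mu_i^{n-t}$. Then $Zw_i=Y_i\psi_i$, where $Y_i$ is a sum of the form in Lemma 5(b). Thus $1/Y_i=O_P(1)$.

The Gram matrix of the $\psi_i$ has trace $q$. By Cauchy's determinant formula, its determinant is
$$\prod_{i<j}\frac{|\mu_i-\mu_j|^2}{|1-\mu_i\overline{\mu_j}|^2}\ge\gamma^{q(q-1)} .$$
Its smallest eigenvalue is therefore bounded below. For $w=\sum_ic_iw_i$, we obtain $\|Zw\|^2\ge c\sum_i|c_iY_i|^2$, while $|w|_*\le\sum_i|c_i|$. This again proves (11).

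**Step 3: joining the two parts.** Let $X^-w$ consist of the entries of $Xw$ with $t\le n/2$, and fix $\epsilon>0$. There are $\delta\in(0,1)$ and $\eta_n\to0$ such that, for large $n$, the following hold with probability at least $1-\epsilon$, for all real $w_0\in E_0$ and $w_1\in E_1$:
$$|X^-w_0|\ge\delta|w_0|_V,\qquad |Xw_0|\le|w_0|_V/\delta,$$
$$|Xw_1|\ge\delta|w_1|_V,\qquad |X^-w_1|\le\eta_n|w_1|_V .$$
These follow, in order, from part (ii) and Lemma 2; Markov's inequality; (9) and (11); and (8) and (10).

If $|w_0|_V\le\delta^2|w_1|_V/2$, then $|X(w_0+w_1)|\ge\delta|w_1|_V/2$. Otherwise, $|X^-(w_0+w_1)|\ge\delta|w_0|_V/2$ for large $n$. In both cases,
$$|X(w_0+w_1)|\ge c_\delta\big(|w_0|_V+|w_1|_V\big)\ge c_\delta|w_0+w_1|_V . \tag{12}$$
This proves part (iii). ∎

## Appendix C. Proof of Theorem 3

To pass from weak approximation to coverage, we must exclude atoms in the limit. Put $W^\circ=\operatorname{tr}(\Sigma^{-1}U^\top G^{-1}U)$.

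**Lemma 6.** *Under the conditions of Theorem 3, every subsequential weak limit of $W^\circ$ along a sequence $A_n\in\Theta_n$ is atomless.*

*Proof.* Pass to a further subsequence as in Section B.4, on which $(U,G)$ also converges weakly.

**Case 1: $q=0$.** By Lemma 3, we may take the innovations to be Gaussian. Suppose the limit has an atom at $x$. Then $Q=(W^\circ-x)\det G$ is a polynomial of degree at most $2d+2$ in the innovations, and its weak limit has an atom at zero. The Carbery–Wright inequality forces $\mathbb E|Q|\to0$. By Theorem 2, $W^\circ\to x$ in probability. We rule this out by a change of measure.

Let $\zeta_t$ and $v_t$ be the first coordinates of $z_t$ and $\Sigma^{-1/2}u_t$. For fixed $\tau>0$, put
$$\mathcal L_\tau=\tau\sum_t\zeta_tv_t-\frac{\tau^2}2|\zeta|^2\ \le\ \frac{(\sum_t\zeta_tv_t)^2}{2|\zeta|^2}\ \le\ \frac{W^\circ}2 .$$
Under the probability measure $d\mathbb P_\tau=e^{\mathcal L_\tau}d\mathbb P$, the variable $v_t$ acquires the conditional mean $\tau\zeta_t$. By linearity, $\zeta=\tilde\zeta+\tau R\zeta$, where $\tilde\zeta$ has the original law of $\zeta$. Here $R$ is deterministic and strictly lower triangular, with $\|R\|_F^2\le d\|\Sigma\|$.

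Lemma 7 shows that $|\zeta|$ is tight under $\mathbb P_\tau$. Since $\mathbb E_\tau\exp(\mathcal L_\tau-\tau^2|\zeta|^2)=1$, the variable $\mathcal L_\tau$ is bounded above in $\mathbb P_\tau$-probability. Thus $\mathbb P_\tau$ is contiguous to $\mathbb P$. It follows that
$$\mathbb E\big[e^{\mathcal L_\tau};\ \mathcal L_\tau\le x+1\big]=\mathbb P_\tau(\mathcal L_\tau\le x+1)\to1 \tag{13}$$
for each $\tau$.

Under $\mathbb P$, both $\sum_t\zeta_tv_t$ and $|\zeta|^{-2}\le\|G^{-1}\|$ are tight. Hence the upper limit in $n$ of the left side of (13) tends to zero as $\tau\to\infty$. This is a contradiction.

**Case 2: $q\ge1$.** Here A2 holds. Take $\ell$ from (8) and put $m=n-\ell$. Choose real bases of $E_0$ and $E_1$, each orthonormal for $|\cdot|_V$. Let $(X_0,X_1)$ be the resulting design matrix. By (12), its Gram matrix has a tight inverse.

Form $\tilde X_0$ by setting the last $\ell$ rows of $X_0$ to zero. Form $\tilde X_1$ by setting the first $m$ rows of $X_1$ to zero, and keeping only the contribution of $u_1,\dots,u_m$ in the other rows. Lemma 2 and (10) give
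$$\mathbb E\|X_0-\tilde X_0\|_F^2\le C\ell/n,\qquad \mathbb E\|X_1-\tilde X_1\|_F^2\le C\|D^\ell\|^2 .$$
For the second bound, the discarded part of the column $Xw$ has expected squared length at most $Cw^\top(V_m+V_\ell)w$.

Both differences have predictable rows. The modification therefore changes the score, as well as the Gram matrix, by $o_P(1)$. The two new blocks have disjoint supports, so
$$W^\circ=W_0+W_1+o_P(1),$$
where $W_i$ is the statistic computed from $\tilde X_i$. The variable $W_0$ depends only on $u_1,\dots,u_m$.

With probability tending to one, $\tilde X_1$ has rank $q$. Its columns then span the restriction of the real sequences in $\mathcal E$ to $(m,n]$, which is a deterministic space. Let $\Pi$ be the projection onto it. We may therefore take
$$W_1=\sum_{m<s,t\le n}\Pi_{st}\,u_s^\top\Sigma^{-1}u_t ,$$
which is independent of $W_0$. It remains to show that the weak limits of $W_1$ are atomless.

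Along a subsequence, either $\max_t\Pi_{tt}\to0$ or some $\Pi_{tt}\ge c$. In the first case, $W_1\Rightarrow\chi^2_{qk}$ by the Lindeberg theorem. In the second, condition on all innovations except $u_t$ and apply Lemma 5(a). ∎

*Proof of Theorem 3.* Let $F^{(n)}$ be deterministic centered laws with $d_2(F^{(n)},F)\to0$, and let $A_n\in\Theta_n$. Take a subsequence along which $\Xi$ converges weakly under the true innovations. The limit of $G$ is invertible by Theorem 2, and the third component of $\Xi$ tends to $\Sigma$.

The limit is the same under i.i.d. innovations from $F$. Under A2 this is immediate, and under A1 it follows from Lemma 3. By Theorem 1, the limit is also the same under $F^{(n)}$. Equation (2), Lemma 6 and Pólya's theorem now yield
$$\sup_{A\in\Theta_n}\sup_x|J_n(x;A,F^{(n)})-J_n(x;A)|\to0 . \tag{14}$$
The ergodic theorem gives $d_2(F_n,F)\to0$. Lemma 1 and Theorem 2 then give $d_2(\hat F,F)\to0$ in probability, uniformly in the true parameter. Since (14) holds for every sequence $F^{(n)}$, part (i) follows.

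For (ii), work along a subsequence on which $W(A_n)$ has a limiting distribution function $J$. This function is continuous. For each small $\epsilon>0$, part (i) places $\hat q(A_n)$ between the $1-\alpha-\epsilon$ and $1-\alpha+\epsilon$ quantiles of $J$, with probability tending to one. Letting $\epsilon\downarrow0$ proves (ii).

Finally, the laws $J_n(\cdot;A')$ are asymptotically tight, uniformly in $A'$. By (i), $\sup_{A'}\hat q(A')=O_P(1)$. Hence $\|(A'-A)S^{1/2}\|_F=O_P(1)$ uniformly over $A'\in\mathcal C$, and Theorem 2 gives (iii). ∎

## Appendix D. Proof of Theorem 4

### D.1 The normal approximation

Put $N=n-h$, and in this subsection define $V,z_t,G$ with sample size $N$. We prove the following statement.

> (∗) For any sequence of parameters and innovations satisfying A4 with a common $\kappa$, if $h=o(n)$ and $G^{-1}=O_P(1)$, then $T_h\Rightarrow N(0,1)$.

Since $\mathcal T_n\subset\mathcal T_N$ and $\mathcal A_n\subset\mathcal A_N$, Theorem 2 then gives part (i). The decomposition and the reversed martingale below follow [12].

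Iterating (1) gives
$$a^\top y_{t+h}=\beta^\top y_t+(\text{a linear function of }x_t)+\xi_t,\qquad \xi_t=\sum_{l=1}^hc_l^\top u_{t+l},$$
where $\beta=\Psi_h^\top a$ and $c_l=\Psi_{h-l}^\top a$. Note that $c_h=a\neq0$. Let $P$ be the projection onto the column space of $(x_1,\dots,x_N)^\top$. Then
$$\hat u=(I-P)u,\qquad\hat\beta-\beta=(\hat u^\top\hat u)^{-1}\hat u^\top\xi,\qquad\hat\xi=(I-P)\xi-\hat u(\hat\beta-\beta).$$
Rescaling $\xi$ does not change $T_h$, so assume $\sum_l|c_l|^2=1$. Write $\Sigma=\mathbb Eu_tu_t^\top$.

**Step 1: the projection is negligible.** Burkholder's inequality gives $\|\xi_t\|_{L^8}\le C$ and $\|z_t\|_{L^4}^2\le C\operatorname{tr}(V^{-1}\Gamma_{t-1})$. Thus
$$\sum_t\|z_t\|_{L^4}^2\le C. \tag{15}$$
For each $l\ge0$, the martingale $\sum_tz_tu_{t+l}^\top$ therefore has second moment at most $C$. Since $\sum_l|c_l|\le\sqrt h$, we obtain $\sum_tz_t\xi_t=O_P(\sqrt h)$. Using $G^{-1}=O_P(1)$,
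$$|(Pu)_t|\le|z_t|\,O_P(1),\qquad|(P\xi)_t|\le|z_t|\,O_P(\sqrt h),\qquad u^\top P\xi=O_P(\sqrt h), \tag{16}$$
where the $O_P$ factors do not depend on $t$. Also, $\hat u^\top\hat u/N=\Sigma+o_P(1)$.

**Step 2: a law of large numbers.** We show that
$$\frac1N\sum_t\xi_t^2u_tu_t^\top=\Omega+o_P(1),\qquad \Omega=\sum_l\mathbb E\big[(c_l^\top u_{t+l})^2u_tu_t^\top\big]\succeq\kappa^{-2}I . \tag{17}$$
Fix a unit vector $e$, and expand $\xi_t^2$ in $\sum_t\xi_t^2(e^\top u_t)^2$. The square terms have mean $Ne^\top\Omega e$. By A4, their standard deviation is at most $\sqrt{\kappa N}$.

Set $c_l=0$ outside $1\le l\le h$. The cross terms equal $2\sum_{r\le n}u_r^\top Y_r$, where
$$Y_r=\sum_{r-h<s<r}R_{rs}u_s,\qquad R_{rs}=\sum_{t=1}^N(e^\top u_t)^2c_{r-t}c_{s-t}^\top .$$
The matrix $R_{rs}$ is $\mathcal F_{s-1}$-measurable, and
$$\|R_{rs}\|_{L^4}\le C\sum_t|c_{r-t}||c_{s-t}|\le C.$$
The inequalities of Hölder and Burkholder give $\|Y_r\|_{L^{8/3}}\le C\sqrt h$, and hence $\|u_r^\top Y_r\|_{L^2}\le C\sqrt h$. These terms are martingale differences in $r$. Their sum is $O_P(\sqrt{nh})=o_P(N)$, which proves (17).

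**Step 3: the numerator.** Let $g=\Sigma^{-1}\nu$. The variables $\xi_tg^\top u_t$ are bounded in $L^4$, and by A4 they are martingale differences in reversed time. McLeish's theorem, together with (16) and (17), gives $\hat\beta-\beta=O_P(N^{-1/2})$ and
$$\frac{\sqrt N\,\nu^\top(\hat\beta-\beta)}{(g^\top\Omega g)^{1/2}}\Rightarrow N(0,1).$$

**Step 4: the standard error.** By (16), $|\hat u_t|\le|u_t|+O_P(1)$ uniformly in $t$. Consequently,
$$\sum_t|\hat\xi_t\hat u_t-\xi_tu_t|^2\le O_P(h)\sum_t|z_t|^2(1+|u_t|^2)+O_P(N^{-1})\sum_t(1+|u_t|^4)+O_P(1)\sum_t\xi_t^2|z_t|^2 .$$
By (15), this is $O_P(h)=o_P(N)$. Together with (17), it gives $N\hat s^2=g^\top\Omega g+o_P(1)$. This proves (∗). ∎

### D.2 The bootstrap

Return to sample size $n$. The pilot residuals differ from the innovations by a total squared error of $\operatorname{tr}(U^\top G^{-1}U)=O_P(1)$. Thus $\hat F$ has covariance $\Sigma+o_P(1)$ and eighth moment $O_P(1)$. With probability arbitrarily close to one, i.i.d. draws from $\hat F$ satisfy A4 for some fixed $\kappa'$.

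Let $A\in\mathcal T_n$. The companion matrix $\hat M$ of $\hat A$ is the least squares coefficient of $x_{t+1}$ on $x_t$. Since $x_1=0$,
$$\hat MS\hat M^\top\preceq\sum_{t=1}^nx_{t+1}x_{t+1}^\top=S+x_{n+1}x_{n+1}^\top\preceq\big(1+x_{n+1}^\top S^{-1}x_{n+1}\big)S .$$
Lemma 2 gives $\mathbb E\,x_{n+1}^\top V^{-1}x_{n+1}\le C/n$. By Theorem 2, the spectral radius of $\hat M$ is therefore at most $1+O_P(1/n)$. So, with probability arbitrarily close to one, $\hat A$ lies in the space $\mathcal T_n$ defined by some fixed $K'$. Part (i), applied with $(K',\kappa')$, proves the first claim of part (ii).

Now let $k=1$ and assume A2. Let $F^{(n)}$ be centered laws with bounded eighth moments and $d_2(F^{(n)},F)\to0$. By Theorems 1 and 2, $G^{-1}=O_P(1)$ under $F^{(n)}$, along every sequence of coefficients. Thus (∗) gives a normal approximation under $F^{(n)}$ that is uniform over $\mathbb R^p$ and $h\le h_n$. Since $d_2(\hat F,F)\to0$ uniformly in probability, the second claim follows. ∎

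## Appendix E. Background results

**Burkholder's inequality** [22, Theorem 2.10, with Minkowski's inequality]. For $r\ge2$, martingale differences $e_t$ in a fixed Euclidean space satisfy $\|\sum_te_t\|_{L^r}^2\le C_r\sum_t\|e_t\|_{L^r}^2$.

**McLeish's theorem** [23]. If a real martingale difference array satisfies $\max_t|e_{nt}|\to0$ in $L^2$ and $\sum_te_{nt}^2\to1$ in probability, then $\sum_te_{nt}\Rightarrow N(0,1)$.

**The Carbery–Wright inequality** [24, Theorem 8]. Let $Q$ be a nonzero polynomial of degree at most $m$ in independent standard Gaussian variables. Then $\mathbb P(|Q|\le\eta\,\mathbb E|Q|)\le Cm\eta^{1/m}$ for all $\eta>0$, with an absolute constant $C$.

The last result is a case of Carleman's resolvent inequality.

**Lemma 7.** *If $R\in\mathbb R^{n\times n}$ is strictly lower triangular, then $\|(I-R)^{-1}\|^2\le\exp(1+\|R\|_F^2)$.*

*Proof.* The squared singular values $s_i$ of $I-R$ have product $1$ and sum $n+\|R\|_F^2$. Thus $\sum_i(s_i-1-\log s_i)=\|R\|_F^2$. Each summand is nonnegative, so $-\log s_i\le1+\|R\|_F^2$ for every $i$. ∎

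## References

[1] N. H. Chan and C. Z. Wei. Limiting distributions of least squares estimates of unstable autoregressive processes. *Annals of Statistics*, 16, 1988.

[2] T. W. Anderson. On asymptotic distributions of estimates of parameters of stochastic difference equations. *Annals of Mathematical Statistics*, 30, 1959.

[3] I. V. Basawa, A. K. Mallik, W. P. McCormick, and R. L. Taylor. Bootstrapping explosive autoregressive processes. *Annals of Statistics*, 17, 1989.

[4] I. V. Basawa, A. K. Mallik, W. P. McCormick, J. H. Reeves, and R. L. Taylor. Bootstrapping unstable first-order autoregressive processes. *Annals of Statistics*, 19, 1991.

[5] M. E. Lopes. A residual bootstrap for high-dimensional regression with near low-rank designs. *Advances in Neural Information Processing Systems*, 2014. arXiv version, 2016.

[6] P. J. Bickel and D. A. Freedman. Some asymptotic theory for the bootstrap. *Annals of Statistics*, 9, 1981.

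[7] D. A. Freedman. Bootstrapping regression models. *Annals of Statistics*, 9, 1981.

[8] A. Mikusheva. Uniform inference in autoregressive models. *Econometrica*, 75, 2007.

[9] B. E. Hansen. The grid bootstrap and the autoregressive model. *Review of Economics and Statistics*, 81, 1999.

[10] C. Holberg and S. Ditlevsen. Uniform inference for cointegrated vector autoregressive processes. arXiv:2306.03632.

[11] T. Magdalinos and K. Petrova. Uniform inference with general autoregressive processes. Federal Reserve Bank of New York Staff Report 1151, 2025.

[12] J. L. Montiel Olea and M. Plagborg-Møller. Local projection inference is simpler and more robust than you think. *Econometrica*, 89, 2021.

[13] K.-L. Xu. Local projection based inference under general conditions. Working paper, 2023.

[14] A. Velez. The local projection residual bootstrap for AR(1) models. arXiv:2309.01889, version of March 2025.

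[15] T. L. Lai and C. Z. Wei. Asymptotic properties of general autoregressive models and strong consistency of least-squares estimates of their parameters. *Journal of Multivariate Analysis*, 13, 1983.

[16] M. Simchowitz, H. Mania, S. Tu, M. I. Jordan, and B. Recht. Learning without mixing: towards a sharp analysis of linear system identification. *Conference on Learning Theory*, 2018.

[17] T. Sarkar and A. Rakhlin. Near optimal finite time identification of arbitrary linear dynamical systems. *International Conference on Machine Learning*, 2019.

[18] J.-P. Kreiss and J. Franke. Bootstrapping stationary autoregressive moving-average models. *Journal of Time Series Analysis*, 13, 1992.

[19] P. C. B. Phillips and T. Magdalinos. Inconsistent VAR regression with common explosive roots. *Econometric Theory*, 29, 2013.

[20] F. L. Nazarov. Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type. *Algebra i Analiz*, 5, 1993.

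[21] V. I. Rotar'. Limit theorems for polylinear forms. *Journal of Multivariate Analysis*, 9, 1979.

[22] P. Hall and C. C. Heyde. *Martingale Limit Theory and Its Application*. Academic Press, 1980.

[23] D. L. McLeish. Dependent central limit theorems and invariance principles. *Annals of Probability*, 2, 1974.

[24] A. Carbery and J. Wright. Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$. *Mathematical Research Letters*, 8, 2001.
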